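\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vk}{\varkappa}
\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\indc}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lA}{\langle\!\langle}
\newcommand{\rA}{\rangle\!\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\artanh}{\operatorname{artanh}}

\begin{document}

\title[Two-phase limit of the Vlasov--Boltzmann equation]{The Two-Phase Navier--Stokes Limit of the Vlasov--Boltzmann Equation near the Critical Temperature}
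\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the incompressible Navier--Stokes equations for two immiscible fluids, with a free interface and surface tension, from the Vlasov--Boltzmann equation for a segregating mixture of hard spheres. Renormalized solutions with well-prepared data converge to any classical two-phase flow, on its whole interval of existence. The temperature tends to its critical value in the limit, and the range of the Vlasov potential may be equal to the mean free path. This limit had so far been obtained only by formal expansions, in a different scaling at fixed temperature.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the derivation of a free boundary problem of fluid mechanics from kinetic theory.

Consider two species of identical hard spheres, in which particles of different species also repel each other through a weak potential of Kac type \cite{BL,BELM1}. Their number densities $f_i(t,x,v)\ge0$, with $x\in\bT^3$ and $v\in\bR^3$, satisfy the Vlasov--Boltzmann equation. In the diffusive scaling with Knudsen number $\eps$, it reads
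\begin{equation}\label{VB}
\eps\partial_tf_i+v\cdot\nabla_xf_i-\nabla V_i\cdot\nabla_vf_i=\frac1\eps Q(f_i,f),\qquad i=1,2.
\end{equation}
Here $f=\frac12(f_1+f_2)$ and, with the usual notation,
$$
Q(F,G)=\iint(F'G'_*-FG_*)\,|(v-v_*)\cdot\omega|\,dv_*d\omega .
$$
We write $\rho_i=\int f_idv$ and $j_i=\int vf_idv$, and $\rho,j$ for the same moments of $f$. The potentials are
$$
V_1=\lambda J_\xi\star\rho_2,\qquad V_2=\lambda J_\xi\star\rho_1,\qquad J_\xi(z)=\xi^{-3}J(z/\xi).
$$
The function $J$ is smooth, positive and radial on $\bR^3$, and
\begin{equation}\label{J}
\int J=1,\quad\int z_1^2J=2,\quad\int|z|^4J<\infty,\quad(1+|z|)|\nabla J|+|\nabla^2J|\le CJ .
\end{equation}
An example is $c_1(1+c_2|z|^2)^{-4}$.

The reference temperature and densities are $1$, so that $\lambda$ is the ratio of the critical temperature to the actual one. For $\lambda>1$ the mixture has two phases, $(\rho_1,\rho_2)=(1\pm a,1\mp a)$, where
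\begin{equation}\label{lambda}
\lambda=\frac{\artanh a}{a}.
\end{equation}
Suppose that one phase fills a domain $\Omega(t)$ with boundary $\Sigma(t)$, and the other its complement. Let $d$ be the signed distance to $\Sigma(t)$, positive in $\Omega(t)$. The expected macroscopic equations are
\begin{equation}\label{NS}
\begin{aligned}
&\partial_tU+U\cdot\nabla U-\nu\Delta U+\nabla p=-\sigma(\Delta d)\nabla d\;\delta_{\Sigma(t)},\qquad\Div U=0,\\
&\partial_td+U\cdot\nabla d=0\quad\text{on }\Sigma(t).
\end{aligned}
\end{equation}
Thus the interface is carried by the flow, and the pressure jumps across it according to Laplace's law. The simplest case of our result is the following.

\medskip\noindent{\sc Two-Phase Limit of the Vlasov--Boltzmann Equation}

Take $\xi=\eps$ and $a=\eps^{1/3}$. In units of the mean free path, the only parameter left in \eqref{VB} is then $\lambda\simeq1+\frac13\eps^{2/3}$. Let $(U,\Omega)$ be a classical solution of \eqref{NS}, and let the initial data describe this flow with no excess of free energy. Then, as long as that solution exists,
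$$
\frac{\rho_1-\rho_2}{2a}\to2\indc_{\Omega(t)}-1\qquad\text{and}\qquad\frac j\eps\to U .
$$

\smallskip
The passage from \eqref{VB} to \eqref{NS} was proposed by Bastea, Esposito, Lebowitz and Marra \cite{BELM2,BELM3}. They used matched asymptotic expansions, whose validity they left open. Hydrodynamic limits of this model without a sharp interface are treated in \cite{BELM1}. The minimizers of its free energy are studied in \cite{CCELM}, and the stability of its planar front in \cite{EGM}. To our knowledge, no rigorous derivation of \eqref{NS} from a kinetic equation was available.

Our scaling differs from that of \cite{BELM2,BELM3}. Viscous and capillary forces balance when the free energy of the interface is of order $\eps^2$. These authors achieve this at fixed $\lambda>1$ by taking $\xi\sim\eps^2$. We take $\xi\gtrsim\eps$, and therefore let $\lambda\to1$. \emph{The case of fixed $\lambda$ is not covered here.}

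The proof uses ideas from two theories. On the kinetic side, weak solutions are handled in the framework of \cite{BGL}, with the modulated entropy method \cite{LM,SR}. From Golse and Saint-Raymond \cite{GSR} we take the relaxation estimate for the square root of the density, and the resulting decomposition of the momentum flux. On the geometric side, we use the relative energy for interfaces of Fischer and Hensel \cite{FH} and Fischer, Laux and Simon \cite{FLS}; see \cite{HL,AFM} for its use in phase field models of fluids.

It is known from these models that the main difficulty is the stretching of the transition layer by the flow \cite{AL,AFM}. Stretching changes the surface tension at first order and the energy only at second order, so that Gronwall's inequality does not apply. Abels, Fischer and Moser \cite{AFM} control it by means of the Allen--Cahn dissipation. Here no closed equation for the order parameter is available, and the temperature and pressure could concentrate in the layer. Section \ref{S-equi}, which deals with both points, contains the main new argument.

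\section{Formulation of the problem and main result}

\subsection{Renormalized solutions}

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Set $h(r)=r\ln r-r+1$ and $H(F|G)=\iint h(F/G)G\,dxdv$. Define
$$
\Psi(r_1,r_2)=h(r_1)+h(r_2)+\lambda(r_1-1)(r_2-1)+\kappa(r_1+r_2-2)+\kappa_0,
$$
where $\kappa=-\frac12\ln(1-a^2)$ and $\kappa_0$ is such that $\Psi(1+a,1-a)=0$. By \eqref{lambda}, both $\Psi$ and $\nabla\Psi$ vanish at $(1\pm a,1\mp a)$. The free energy is
$$
\cF=\frac12\sum_iH(f_i|\rho_iM)+\frac12\iint\Psi\big(\rho_1(x),\rho_2(x+\xi z)\big)J(z)\,dzdx .
$$
It is a linear combination of the total energy, entropy and masses, plus a constant. Its dissipation rate is
$$
D=\frac1{16}\sum_{i,k}\int(f_i'f'_{k*}-f_if_{k*})\ln\frac{f_i'f'_{k*}}{f_if_{k*}}\,|(v-v_*)\cdot\omega|\,d\omega dv_*dvdx .
$$

\begin{Def}\label{D-sol}
A renormalized solution of \eqref{VB} on $[0,T]$ is a pair of nonnegative functions $f_i\in C([0,T];w\text{-}L^1(\bT^3\times\bR^3))$ with the following properties.

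(a) Equation \eqref{VB} holds with $f_i$ replaced by $\Gamma(f_i)$ on the left and $Q$ by $\Gamma'(f_i)Q$ on the right, whenever $\Gamma'\in C_c^\infty(0,\infty)$.

(b) There is a family $\Theta(t)$ of measures on $\bT^3$, with values in the nonnegative symmetric matrices, such that
$$
\eps\partial_t\rho_i+\Div j_i=0,\qquad
\eps\partial_tj+\Div\Big(\int v\otimes vf\,dv+\Theta\Big)=-\frac12\sum_i\rho_i\nabla V_i .
$$

(c) For a.e.\ $t$, one has $\cF(t)+\frac12\tr\Theta(t)(\bT^3)+\eps^{-2}\int_0^tD\le\cF(0)<\infty$.
\end{Def}

Rapidly decaying classical solutions have these properties, with $\Theta=0$. They are also the properties produced globally in time by the DiPerna--Lions construction \cite{DPL}: see \cite{Li,ASR} for equations with a force, and \cite{LM} for $\Theta$. The force in \eqref{VB} is Lipschitz in $x$ for fixed $\eps$. We do not repeat that construction for \eqref{VB}, and no existence theorem is used below. Our result holds for every family of solutions in the sense of Definition \ref{D-sol}.

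\subsection{The convergence theorem}

Let $w$ be the width of the transition layer. The parameters are related by
\begin{equation}\label{scal}
\eps=a^2\sqrt w,\qquad\xi=aw,\qquad a\to0,\qquad a^2\lesssim w=o(a).
\end{equation}
Equivalently, $a^3=\eps^2/\xi$ and $\eps\lesssim\xi=o(\eps^{4/5})$. We also set
$$
\delta=\frac\eps\xi=\frac a{\sqrt w}\lesssim1,\qquad m=\frac{\rho_1-\rho_2}{2a},\qquad\chi=2\indc_{\Omega(t)}-1 .
$$

We call $(U,\Omega)$ a \emph{classical solution} of \eqref{NS} on $[0,T]$ if $U$ is Lipschitz in $(t,x)$, $U\in L^\infty_tW^{2,\infty}_x$, and $d$ is of class $C^3$ in $(t,x)$ near the interface. Solutions that are smooth on each side of the interface are of this kind, because $\nabla U$ has no jump when the two viscosities are equal. For the local theory of such problems, see \cite{KPW}.

\begin{Thm}\label{T-main}
Assume \eqref{J}, \eqref{lambda} and \eqref{scal}. Let $(U,\Omega)$ be a classical solution of \eqref{NS} on $[0,T]$, where $\sigma=\sqrt6/9$ and $\nu$ is the hard sphere viscosity \eqref{nu}. Consider a family of renormalized solutions of \eqref{VB} such that $m(0)\to\chi(0)$ and $j(0)/\eps\to U(0)$ in the sense of distributions, and
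\begin{equation}\label{prep}
\varlimsup\frac{\cF(0)}{\eps^2}\le\frac12\int|U(0)|^2dx+\sigma|\Sigma(0)| .
\end{equation}
Then
$$
m\to\chi\quad\text{and}\quad j/\eps\to U\qquad\text{in }L^\infty(0,T;L^1(\bT^3)),
$$
and $\eps^{-2}H\big(f_i\,|\,\rho_iM(v-\eps U)\big)\to0$ in $L^\infty(0,T)$ for $i=1,2$.
\end{Thm}

Initial data of this kind exist for every $(U(0),\Omega(0))$: see Appendix A. No smallness is required of $U$, $\Omega$ or $T$.

\subsection{Tools and notations}

\emph{Norms.} We write $X\lesssim Y$ for $X\le CY$, with $C$ independent of $\eps$. The symbol $O(\tau)_{L^p}$ denotes a family whose norm in $L^p((0,T)\times\bT^3)$ is $O(\tau)$, and similarly for $o(\tau)_{L^p}$. Functions of $z$ are integrated against $J(z)dz$, and functions of $v$ against $Mdv$. The corresponding averages are $[\,\cdot\,]$ and $\la\cdot\ra$, and $\|\cdot\|_M$ is the norm of $L^2(Mdv)$. We write $F^z(x)=F(x+\xi z)$ and $S(U)=\frac12(\nabla U+\nabla U^T)$.

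\smallskip
\emph{The linearized collision integral.} Let $\lA\cdot\rA$ be the integral against $|(v-v_*)\cdot\omega|MM_*d\omega dv_*dv$, and set
$$
|q|_*^2=\lA q^2\rA,\qquad|q|_\flat^2=\lA q^2/(1+|v-v_*|)\rA .
$$
The operator $\mathcal L$ is defined by $\la\eta\mathcal Ly\ra=\lA\eta(y+y_*-y'-y'_*)\rA$. By Grad's theory \cite{Gr}, it is self-adjoint and Fredholm, with domain $L^2((1+|v|)^2Mdv)$. Let $\Pi$ be the orthogonal projection on its nullspace, spanned by $1,v,|v|^2$. The same theory for a bounded kernel gives
\begin{equation}\label{gap}
\|y-\Pi y\|_M\lesssim|y+y_*-y'-y'_*|_\flat .
\end{equation}
Let $A=v\otimes v-\frac13|v|^2I$, and let $\hat A$ solve $\mathcal L\hat A=A$, $\Pi\hat A=0$. The field $\hat A$ is even and, by isotropy,
\begin{equation}\label{nu}
\la\hat A\,(A:S)\ra=2\nu S\ \text{ for $S$ symmetric and traceless},\qquad\nu=\tfrac1{10}\la\hat A:A\ra .
\end{equation}

We need to know that $\|\eta\|_+:=\|(1+|v|)\eta\|_M+\|\nabla\eta\|_M$ is finite for $\eta=\hat A$. After conjugation by $\sqrt M$, the operator $\mathcal L$ is multiplication by a Lipschitz function comparable to $1+|v|$, minus the integral operator with kernel
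$$
\frac{c_1}{|u|}\exp\Big(-\frac{|u|^2}8-\frac{((v+v_*)\cdot u)^2}{8|u|^2}\Big)-c_2|u|e^{-(|v|^2+|v_*|^2)/4},\qquad u=v-v_* .
$$
The $v$-gradient of this kernel is $\lesssim(1+|v_*|)|u|^{-2}e^{-|u|^2/16}$. Young's inequality then gives $\sqrt M\hat A\in H^1$, so that $\|\hat A\|_+<\infty$.

\smallskip
\emph{The extended normal.} Let $n=\vartheta(d)\nabla d$. Here $\vartheta$ is a smooth even cutoff with small support, $\vartheta(0)=1$, and $1-\vartheta(d)^2\gtrsim\min(1,d^2)$. Let $\tilde d$ be a smooth, odd, nondecreasing truncation of $d$, equal to $d$ near $\Sigma(t)$ and locally constant outside a tubular neighborhood. Since $\nabla\chi=2n\,\delta_{\Sigma(t)}$, the first equation in \eqref{NS} says that
\begin{equation}\label{NS2}
\partial_tU+U\cdot\nabla U-\nu\Delta U-\tfrac\sigma2\chi\nabla\Div n\quad\text{is a gradient}.
\end{equation}

\subsection{Outline of the proof}

We introduce a modulated free energy $\cE_\eps$, with weak limit $\cE$. The aim is to bound every error term by $C(L\int_0^t\cE+e^{-L})$, for all $L\ge1$. This forces $\cE=0$.

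\emph{Step 1.} The free energy controls a Modica--Mortola functional of a regularized order parameter (Section \ref{S-dens}).

\emph{Step 2.} The dissipation controls the distance to local equilibrium. This yields moment equations, in which the chemical potentials appear (Section \ref{S-vel}).

\emph{Step 3.} These equations prevent the hydrodynamic fluctuations from concentrating in the layer. We then test the equation for the difference of the chemical potentials against the dilation mode of the profile. This bounds the stretching (Section \ref{S-equi}).

\emph{Step 4.} We identify the capillary and viscous stresses (Section \ref{S-flux}), and conclude in Section \ref{S-proof}.

\section{Controls on the macroscopic densities}\label{S-dens}

\subsection{The order parameter}

The following lemma is proved in Appendix A.

\begin{Lem}\label{L-Psi}
Write $r_1=1+\alpha+\gamma$, $r_2=1+\alpha-\gamma$ and $\beta=\gamma^2-a^2$. There is $c_0\in(0,\frac12)$ such that, for small $a$:

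(a) if $|\alpha|+|\gamma|\le c_0$, then $\Psi\asymp\alpha^2+\beta^2$ and
$$
\Psi=2\big(\alpha-\tfrac\beta4\big)^2+\tfrac{\beta^2}{24}+\Psi^\flat,\qquad|\nabla_{\alpha,\beta}\Psi^\flat|\lesssim(a^2+|\alpha|+|\beta|)(|\alpha|+|\beta|);
$$

(b) otherwise $\Psi\gtrsim1+r_1+r_2$;

(c) projecting $(r_1,r_2)$ on the square $[1-a,1+a]^2$ does not increase $\Psi$.
\end{Lem}

Let $\Phi_1$ and $\Phi_2$ be the projections of $(\rho_1-1)/a$ and $(1-\rho_2)/a$ on $[-1,1]$. Let $K$ be the radial probability density with $\nabla K=-\frac12zJ$, and set
$$
\vp=K_\xi\star\Phi_2,\qquad s(\vp)=\frac{1-\vp^2}{\sqrt{24}},\qquad b=\frac{s(\vp)}{\sqrt w},\qquad P=\sqrt w\,\nabla\vp .
$$
If $\psi(\vp)=\int_0^\vp s$, then $\psi(\pm1)=\pm\sigma/2$ and $\nabla\psi(\vp)=bP$. We shall often use that $0\le b\le w^{-1/2}$. Define also $b_1=s(\Phi_1)/\sqrt w$ and, as functions of $(t,x,z)$,
$$
e=\frac{\Psi(\rho_1,\rho_2^z)}{2\eps^2},\qquad N=\frac1{\sqrt w}\Big(\frac{\Phi_1-\Phi_2^z}{2a}+\frac{1-\Phi_1^2}4\Big).
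$$
Finally let $\cX=\{|\Phi_1|=1\}\cup\{|\Phi_2^z|=1\}$. Outside $\cX$, the truncations are inactive.

\begin{Lem}\label{L-phi}
One has $e\ge(1-Ca)(N^2+\frac12b_1^2)$ everywhere, and $e\le(1+Ca)(N^2+\frac12b_1^2)$ outside $\cX$. Moreover
\begin{equation}\label{Ndec}
N=N_0-\tfrac12z\cdot P+N_1,\qquad N_0=[N],\quad[N_1]=0,\quad[zN_1]=0 .
\end{equation}
The following bounds hold uniformly in time:
\begin{gather}
\Phi_1-\vp,\ \ \Phi_2-\vp,\ \ \Phi_2^z-\vp=O(a\sqrt w)_{L^2},\label{close}\\
\sum_k\min(1,\xi^2|k|^2)|\hat\Phi_2(k)|^2\lesssim a^2w,\label{Four}\\
m-\vp=O(\sqrt w)_{L^2}+O(\eps^2/a)_{L^1}.\label{mphi}
\end{gather}
\end{Lem}

\begin{proof}
At the projection of $(\rho_1,\rho_2^z)$ on the square, one has $\alpha=\frac a2(\Phi_1-\Phi_2^z)$ and $\gamma=a\Phi_1-\alpha$. Hence
\begin{equation}\label{ab}
\alpha=\eps\big(N-\tfrac{\sqrt6}2b_1\big),\qquad\beta=-\sqrt{24}\,\eps b_1+O(a|\alpha|).
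\end{equation}
Both bounds on $e$ follow from Lemma \ref{L-Psi}. Since $[z\Phi_2^z]=2\xi\nabla\vp$, we have $[zN]=-P$, which is \eqref{Ndec}.

By \eqref{prep}, $N$ and $b_1$ are bounded in $L^\infty_tL^2$. So $\Phi_1-\Phi_2^z=O(a\sqrt w)_{L^2}$, and the same holds for $\Phi_2^z-\Phi_2^{z'}$. Since $1-\hat J(k)^2\asymp\min(1,|k|^2)$, Plancherel's formula gives \eqref{Four}, and then \eqref{close}.

Finally, $(|r_i-1|-a)_+\lesssim\sqrt\Psi/a+\Psi$ by Lemma \ref{L-Psi}. This bounds the parts of $\rho_i$ removed by the truncation, and proves \eqref{mphi}.
\end{proof}

In particular $b_1-b=O(a)_{L^2}$. Since $|\psi(\vp)-\frac\sigma2\vp|\lesssim s(\vp)$, we also have
\begin{equation}\label{mpsi}
\tfrac\sigma2m-\psi(\vp)\to0\quad\text{in }L^\infty_tL^1_x .
\end{equation}

\subsection{The modulated free energy}

Set
$$
\cE_\eps(t)=\frac1{2\eps^2}\Big(\sum_iH\big(f_i|\rho_iM(v-\eps U)\big)+\tr\Theta(\bT^3)\Big)+\int\Big([e]+\frac\sigma2m\Div n\Big)dx .
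$$
Expanding the relative entropies gives
\begin{equation}\label{Eexp}
\cE_\eps=\frac{\cF+\frac12\tr\Theta(\bT^3)}{\eps^2}+\int\Big(\frac12\rho|U|^2-\frac{j\cdot U}\eps+\frac\sigma2m\Div n\Big)dx .
\end{equation}
Thus $\cE_\eps$ is bounded in $L^\infty(0,T)$. With the convention $\Theta(0)=0$, the assumptions give $\varlimsup\cE_\eps(0)\le0$.

Let $R=P-bn$. By \eqref{Ndec} and \eqref{mpsi}, the last integral in the definition of $\cE_\eps$ is equal, up to $o(1)$ uniformly in $t$, to
\begin{multline}\label{coerc}
\int\Big(\big[e-(1-Ca)(N^2+\tfrac12b_1^2)\big]+N_0^2+[N_1^2]\\
+\tfrac12|R|^2+\tfrac12(1-|n|^2)b^2\Big)dx .
\end{multline}
Each term here is nonnegative. It is enough to prove the theorem along a subsequence, so we assume that $\cE_\eps\to\cE\ge0$ in $L^\infty(0,T)$ weak-$*$.

\smallskip
\emph{Remainders.} For $p=1,2$, the symbol $\cR_p$ denotes any family $X$ such that
$$
\varlimsup\int_I\|X(t)\|_{L^p}^p\,dt\le C\int_I\cE\,dt\quad\text{for every interval }I\subset(0,T).
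$$
The constant $C$ never depends on the parameter $L$ used below. Note that $\cR_2\cR_2=\cR_1$, and that $o(1)_{L^p}=\cR_p$.

\smallskip
Define
$$
R_0=n\cdot P-b,\qquad\fa=\indc_\cX+|\Phi_1-\vp|+|\Phi_2^z-\vp|,\qquad\cG=\{\tfrac12\le\rho_1,\rho_2\le2\}.
$$

\begin{Lem}\label{L-rem}
The families $N_0$, $N_1$, $R$, $R_0$ and $(1-|n|^2)^{1/2}b$ are $\cR_2$. The families $e-N^2-\frac12b^2$, $e\indc_\cX$ and $\eps^{-2}(1+\rho_1+\rho_2)\indc_{\cG^c}$ are $\cR_1$. Moreover
\begin{equation}\label{ab0}
(1+|z|)\fa b=o(1)_{L^2}.
\end{equation}
\end{Lem}

\begin{proof}
The first assertion, and that on $e-N^2-\frac12b^2$, follow from \eqref{coerc} and $R_0=n\cdot R-(1-|n|^2)b$. In particular $N=-\frac12b\,z\cdot n+\cR_2$.

On $\cX$ one has $s(\vp)\lesssim|\Phi_1-\vp|+|\Phi_2^z-\vp|$. So $\fa b=O(a)_{L^2}$ by \eqref{close}. Since $|z|^2b=O(1)_{L^2}$, interpolation gives \eqref{ab0}. Hence $N\indc_\cX$ and $b\indc_\cX$ are $\cR_2$, and $e\indc_\cX=\cR_1$. The assertion on $\cG^c$ then follows from Lemma \ref{L-Psi}(b).
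\end{proof}

\subsection{The potentials}

Fix a function $\Gamma$ equal to $\ln$ on $[\frac18,8]$, with $\Gamma'\in C_c^\infty(0,\infty)$. The truncated chemical potentials are
$$
\mu_i=\Gamma(\rho_i)+V_i+\kappa-\lambda .
$$
Let $\Psi_\pm$ be the value of $\partial_1\Psi\pm\partial_2\Psi$ at $(\rho_1,\rho_2^z)$, with $\ln$ replaced by $\Gamma$. Then $2\mu_1=[\Psi_++\Psi_-]$ and, for every bounded function $Y(x)$,
\begin{equation}\label{pair}
\int Y(\mu_1-\mu_2)\,dx=\frac12\int\big[(Y+Y^z)\Psi_--(Y^z-Y)\Psi_+\big]dx .
\end{equation}

\begin{Lem}\label{L-pot}
One has
\begin{align}
\nabla V_i/\delta&=(-1)^ibn+\cR_2+\eps\cR_1,\label{force}\\
\Psi_+/\eps&=4N+\fa\cR_2+o(1)_{L^2}+O(\eps)_{L^1},\label{Psi+}\\
\Psi_-/(a\eps)&=-2\vp N+2s'(\vp)b+\fa\cR_2+o(1)_{L^2}+\sqrt w\,\cR_1.\label{Psi-}
\end{align}
Consequently $\mu_1/\eps=\cR_2+o(\sqrt w)_{L^1}$ and $b\,(\mu_1/\eps-2N_0)=o(1)_{L^1}$.
\end{Lem}

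\begin{proof}
Here $\alpha,\beta,\gamma$ refer to the untruncated pair $(\rho_1,\rho_2^z)$. Outside $\cX$ they satisfy \eqref{ab}, while on $\cX$ we use $|\alpha|\lesssim\sqrt\Psi+\Psi$. This gives
$$
\alpha/\eps=-\tfrac12(z\cdot n+\sqrt6)\,b+\cR_2+\eps\cR_1 .
$$
Now
$$
\xi\nabla V_1(x)=-2\lambda\int\alpha(x,z)\nabla J\,dz,\qquad\xi\nabla V_2(x)=2\lambda\int\alpha(x-\xi z,z)\nabla J\,dz .
$$
Shifting $b$ or $bn$ by $\xi z$ changes it by $O(a|z|)$ in $L^2$. Since $|\nabla J|\lesssim J$ and $\int(z\cdot n)\nabla J=-n$, we obtain \eqref{force}.

In case (a) of Lemma \ref{L-Psi}, one has $\Psi_+=\partial_\alpha\Psi$ and $\Psi_-=2\gamma\partial_\beta\Psi$. Outside $\cX$, therefore,
$$
\frac{\Psi_+}\eps=4N+O(a)_{L^2},\qquad\frac{\Psi_-}{a\eps}=-(\Phi_1+\Phi_2^z)\Big(N+\frac b{\sqrt6}\Big)+O(a)_{L^2}.
$$
We replace $\Phi_1+\Phi_2^z$ by $2\vp$ by means of \eqref{ab0}, and note that $s'(\vp)=-\vp/\sqrt6$.

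On $\cX$, both cases of Lemma \ref{L-Psi} give $|\Psi_+|\lesssim\sqrt\Psi+\Psi$ and $|\Psi_-|\lesssim a\sqrt\Psi+\Psi/a$. Since $e\indc_\cX=\cR_1$, this proves \eqref{Psi+} and \eqref{Psi-}. The last assertions follow by averaging in $z$ and using \eqref{ab0}.
\end{proof}

We shall use two auxiliary lengths,
$$
\ell=w/\Lambda,\qquad\ell'=\Lambda w,\qquad\text{where }\Lambda=w^{-1/20}.
$$
Since $a\lesssim\sqrt w$, one has $\eps\lesssim\xi=o(\ell)$. We say that a family is \emph{slowly varying} if shifts of size at most $\eps\ell$ in $t$ and $\ell$ in $x$ change it by $o(1)$ in $L^2(I\times\bT^3)$, uniformly in the shift, for each compact $I\subset(0,T)$.

\begin{Lem}\label{L-slow}
The family $\vp/\sqrt w$ is slowly varying.
\end{Lem}

\begin{proof}
Let $\tilde\vp=J_\xi\star(1-\rho_2)/a=(\rho_1-1-2[\alpha])/a$. The entropy bound gives $|j_2|\le\sqrt{\rho_2}\,O(\eps)_{L^2}=O(\eps)_{L^2}+O(\eps^2)_{L^1}$. With the conservation of mass and \eqref{force}, this yields
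$$
|\eps\partial_t\tilde\vp|+|\nabla\tilde\vp|=O(w^{-1/2})_{L^2}+O(a^2)_{L^1}.
$$
So the shifts change $\tilde\vp$ by $o(\sqrt w)_{L^2}+o(w)_{L^1}$. The difference $\tilde\vp-(\rho_1-1)/a$ is of the same form. After projection on $[-1,1]$, such differences become $o(\sqrt w)_{L^2}$. We conclude with \eqref{close}.
\end{proof}

\section{Controls on the velocity dependence}\label{S-vel}

We work in the frame moving with the fluid. Set
$$
G_i(t,x,v)=\frac{f_i(t,x,v+\eps U)}{M(v)},\qquad y_i=\sqrt{G_i/\rho_i}-1,\qquad\fh_i=\rho_i\la h(G_i/\rho_i)\ra,
$$
with $y_i=0$ where $\rho_i=0$, and
$$
q_{ik}=\eps^{-2}\Big(\sqrt{G_i'G'_{k*}}-\sqrt{G_iG_{k*}}\Big).
$$
Define $y,\fh,q$ in the same way from $G=\frac12(G_1+G_2)$. One has $\rho_i\|y_i\|_M^2\le\fh_i$ and $\la y_i\ra=-\frac12\|y_i\|_M^2$. By convexity,
\begin{equation}\label{diss}
\fh\le\tfrac12(\fh_1+\fh_2)=\eps^2\cR_1,\qquad\int|q|_*^2dx\le\frac14\sum_{i,k}\int|q_{ik}|_*^2dx\le\frac D{\eps^4}.
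\end{equation}
The hydrodynamic fluctuation is
$$
g=\frac2\eps\indc_\cG\big(\Pi y_1-\la y_1\ra\big)=\tilde u\cdot v+\tfrac12\theta(|v|^2-3).
$$
Its coefficients $\tilde u$ and $\theta$ are $\cR_2$, and they are $O(1/\eps)$ pointwise. Part (a) of the next lemma is the argument of \cite[Lemma 3.1]{GSR}, centered at the local density.

\begin{Lem}\label{L-relax}
(a) One has $\rho_i\|y_i-\Pi y_i\|_M\lesssim\fh_i+\eps^2|q_{ii}|_*$.

(b) For $L\ge1$, one has $\rho_i\la(1+|v|^2)y_i^2\ra\lesssim L\fh_i+\eps^2e^{-L}|q_{ii}|_*$.

Both bounds also hold for $\rho,y,\fh,q$.

(c) One has $\indc_\cG\|2y_i-\eps g\|_M=O(\eps^2)_{L^1}$ and $\eps^{-1}\la vG_i\ra=\rho_i\tilde u+O(\eps)_{L^1}$.
\end{Lem}

\begin{proof}
Start from the identity
\begin{equation}\label{sqrt}
\sqrt{\rho_i\rho_k}\,(y_i'+y'_{k*}-y_i-y_{k*})=\eps^2q_{ik}-\sqrt{\rho_i\rho_k}\,(y_i'y'_{k*}-y_iy_{k*}).
\end{equation}
Since $|y_iy_{k*}|_\flat\lesssim\|y_i\|_M\|y_k\|_M$, part (a) follows from \eqref{gap}.

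Where $(1+y)^2\ge e^{2+|v|^2/8}$, one has $(1+|v|^2)y^2\lesssim h((1+y)^2)$. Elsewhere $|y|\lesssim e^{|v|^2/16}$. In that region, the velocities with $|v|^2\le8L$ contribute $O(L\|y\|_M^2)$. For the others we use $y^2\le(\Pi y)^2+2|y||y-\Pi y|$, and obtain $O(\|y\|_M^2+e^{-L}\|y-\Pi y\|_M)$. With (a), this proves (b).

On $\cG$, divide \eqref{sqrt} by $\sqrt{\rho_i\rho_k}$ and subtract the cases $(i,k)=(1,1)$ and $(2,1)$. For $\bar y=y_1-y_2$, we get $|\bar y'-\bar y|_\flat=O(\eps^2)_{L^1}$. By \eqref{gap}, this controls $\bar y-\Pi\bar y$. It then controls $\Pi\bar y$ modulo constants, because the only collision invariants with $y'=y$ are the constants. Since $\la y_i\ra=O(\eps^2)_{L^1}$ on $\cG$, the first part of (c) follows.

For the second part, write $\la vG_i\ra=\rho_i\la v(2y_i+y_i^2)\ra$. Use (b) with $L=1$, the first part of (c) on $\cG$, and Lemma \ref{L-rem} on $\cG^c$.
\end{proof}

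Define $k_i$ and $l_i$ by
$$
\Gamma(G_i)=\Gamma(\rho_i)+\eps g+\eps k_i,\qquad G_i\Gamma'(G_i)=1+\eps l_i .
$$
On $\cG$, one has $|\Gamma(G_i)-\Gamma(\rho_i)-2y_i|+|\eps l_i|\lesssim\min(|y_i|,y_i^2)$. On $\cG^c$, both $\eps k_i$ and $\eps l_i$ are bounded. Therefore
\begin{equation}\label{kl}
k_i,\,l_i=O(\eps)_{L^1},\qquad k_i,\,l_i=\cR_2,\qquad\|k_i\|_M+\|l_i\|_M\lesssim1/\eps .
\end{equation}

\begin{Prop}\label{P-mom}
Let $\cT=\eps\partial_t+(v+\eps U)\cdot\nabla_x$, and let $\eta\in C_c^\infty(\bR^3)$ satisfy $\la\eta\ra=0$. Then
\begin{equation}\label{mom}
\frac1\eps\la v\eta\ra\cdot\nabla\mu_i+\la\eta\cT(g+k_i)\ra+\la\eta\,v\otimes v\ra:\nabla U+\nabla V_i\cdot W_i=C_i+O(\eps)_{L^1},
\end{equation}
where
\begin{align*}
W_i&=\la(\nabla\eta-v\eta)(g+k_i)+v\eta l_i\ra,\\
C_i&=\sum_k\lA\eta\,\Gamma'(G_i)\sqrt{G_iG_{k*}}\,q_{ik}\rA=O(1)_{L^2}+O(\eps)_{L^1}.
\end{align*}
\end{Prop}

\begin{proof}
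Property (a) of Definition \ref{D-sol} extends, by separation of variables, to nonlinearities depending on $(t,x,v)$. With $F_i=\nabla V_i+\eps\cT U$, it gives
$$
(\cT-F_i\cdot\nabla_v)\Gamma(G_i)+v\cdot F_i\,(1+\eps l_i)=\frac{\Gamma'(G_i)}{\eps M}Q(MG_i,MG).
$$
Multiply by $\eta M/\eps$ and integrate in $v$, using $\Div_vF_i=\eps\Div U=0$. On the right, write
$$
G_i'G'_{k*}-G_iG_{k*}=2\eps^2\sqrt{G_iG_{k*}}\,q_{ik}+\eps^4q_{ik}^2 .
$$
This gives \eqref{mom}. The bound on $C_i$ follows from the Cauchy--Schwarz inequality, since $\la(1+|v|)G_k\ra\lesssim\rho_k+\fh_k=O(1)_{L^\infty}+O(\eps^2)_{L^1}$.
\end{proof}

\section{Control of the equipartition defect}\label{S-equi}

The stretching of the layer is measured by $bR_0=b\,n\cdot P-b^2$. The Cauchy--Schwarz inequality only bounds its integral by $\cE^{1/2}$. The purpose of this section is to do better.

\begin{Prop}\label{P-equi}
For each continuous $\zeta$ with $|\zeta|\le1$, each $t\le T$ and each $L\ge1$,
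$$
\varlimsup\Big|\int_0^t\!\!\int\zeta\,bR_0\Big|\lesssim L\int_0^t\cE+e^{-L}.
$$
\end{Prop}

Throughout this section, $\mathcal M$ is a smooth mollifier at the scale $\eps\ell$ in $t$ and $\ell$ in $x$.

\subsection{Non-concentration of the hydrodynamic modes}

\begin{Lem}\label{L-nc}
Let $c$ be slowly varying and supported in $I\times\bT^3$, with $I\subset(0,T)$ a compact interval. Assume that $|c|\le b$. If $X$ is $\theta$, $N_0$ or a component of $\tilde u$, then $\varlimsup|\iint cX|\lesssim\int_I\cE$.
\end{Lem}

\begin{proof}
By Lemma \ref{L-pot}, we may replace $N_0$ with $\mu_1/2\eps$. In all cases, $X=\cR_2+o(\sqrt w)_{L^1}$.

\emph{Step 1: regularity of $X$.} Let $\partial$ stand for $\eps\partial_t$ or $\nabla_x$. Let $\mathcal D$ be the class of families of the form $O(1)_{L^1}+\partial\,O(\eps)_{L^1}$. By \eqref{force} and \eqref{kl}, the term $\nabla V_1\cdot W_1$ is $O(\delta)_{L^1}$. Thus \eqref{mom} shows that each nonconstant coefficient of the polynomial $v\cdot\nabla\mu_1/\eps+(\eps\partial_t+v\cdot\nabla)g$ belongs to $\mathcal D$. In other words,
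$$
\nabla\theta,\qquad S(\tilde u)+\tfrac12\eps\partial_t\theta\,I,\qquad\nabla\big(\mu_1/\eps-\tfrac32\theta\big)+\eps\partial_t\tilde u\quad\in\mathcal D .
$$
The second derivatives of $\tilde u$ are combinations of first derivatives of $S(\tilde u)$. Hence $\nabla^2\tilde u\in\partial\mathcal D$, and then $\nabla^3\mu_1/\eps\in\partial^2\mathcal D$. In all cases $\Delta^2X\in\partial^3\mathcal D$. Since $\eps=o(\ell)$, it follows that $\Delta^2\mathcal MX=O(\ell^{-3})$ in $L^1(I\times\bT^3)$. With $\mathcal S=e^{\ell'^2\Delta}$, we obtain
\begin{equation}\label{high}
(1-\mathcal S)^2\mathcal MX=O(\ell'^4\ell^{-3})_{L^1}=O(\Lambda^7w)_{L^1}=o(\sqrt w)_{L^1}.
\end{equation}

\emph{Step 2: $\mathcal Sb=\cR_2$.} One has $b=\sqrt w\,n\cdot\nabla\vp-R_0$ and $\vp=\frac2\sigma\psi(\vp)+O(\sqrt w)_{L^2}$. The $O(\sqrt w)_{L^2}$ part contributes $O(w/\ell')_{L^2}$ to $\mathcal Sb$. The function $\sqrt w\,\mathcal S(n\cdot\nabla\psi(\vp))$ is $O(\sqrt w)$ in $L^1$ and $O(\sqrt w/\ell')$ in $L^\infty$. Hence it tends to $0$ in $L^2$.

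\emph{Step 3.} Since $c$ is slowly varying and $|c|\le w^{-1/2}$, we may replace $X$ by $\mathcal MX$. By \eqref{high},
$$
\iint cX=\iint\big((2\mathcal S-\mathcal S^2)c\big)\,\mathcal MX+o(1).
$$
The first factor is $O(w^{-1/2})$ pointwise, and is $\cR_2$ by Step 2. The second factor is $\cR_2+o(\sqrt w)_{L^1}$.
\end{proof}

\subsection{Proof of Proposition \ref{P-equi}}

Since $bR_0$ is bounded in $L^\infty_tL^1_x$, we may assume that $\zeta\in C_c^\infty((0,t)\times\bT^3)$. The terms $o(1)$ below may depend on $\zeta$ and $L$. We write $\mathbf E=\int_0^t\cE$.

\smallskip
\emph{Step 1: the multiplier.} Let $\vartheta_0$ be an even function in $C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$. With $\tau=\artanh\vp$, set
$$
\vk(\vp)=\sqrt{24}\,\tau\vartheta_0(\tau/L),\qquad H_1=s\vk,\qquad H_0(\vp)=\int_{-1}^\vp\vk .
$$
Without the cutoff, $H_1$ would be the variation of the profile $\tanh(x/\sqrt{24})$ under dilations. These functions are smooth and compactly supported in $(-1,1)$; for $H_0$, this is because $\vk$ is odd. They satisfy
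$$
|H_0|+|H_1|+|s\vk'|\lesssim1,\qquad|\vk|+|H_1'|\lesssim L,\qquad s\vk'=1\ \text{ for }|\vp|\le\tanh L .
$$

From $b=n\cdot P-R_0$ we obtain the identity
\begin{equation}\label{almost}
\zeta H_1(\vp)=w\Div(\zeta H_0(\vp)n)-wH_0(\vp)\Div(\zeta n)-\sqrt w\,\zeta\vk R_0 .
\end{equation}
So $\zeta H_1$ is close to a divergence. Define
$$
Z_0=e^{w^2\Delta}(\zeta H_0n)-\frac1w\int_0^{w^2}\nabla e^{r\Delta}(\zeta H_1)\,dr,\qquad Y_0=w\Div Z_0 .
$$
Both are obtained from $\zeta H_0n$ and $\zeta H_1$ by convolution with kernels that are bounded in $L^1$. By \eqref{almost},
$$
Y_0=\zeta H_1+e^{w^2\Delta}\big(\sqrt w\,\zeta\vk R_0+wH_0\Div(\zeta n)\big).
$$

Finally let $Y=\mathcal MY_0$ and $Z=\mathcal MZ_0$, so that $Y=w\Div Z$. Then
\begin{equation}\label{Z}
|Y|+|Z|\lesssim1,\qquad|\eps\partial_tZ|+|\nabla Z|\lesssim1/\ell,\qquad Z=O(L\sqrt w)_{L^2}.
\end{equation}
By Lemma \ref{L-slow}, the families $Z/\sqrt w$, $\zeta\vk b$ and $\zeta H_1'bn$ are slowly varying. Since $P=bn+R$, we get
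\begin{equation}\label{Y}
Y/\sqrt w=\zeta\vk b+L\cR_2,\qquad\sqrt w\,\nabla Y=\zeta H_1'bn+L\cR_2 .
\end{equation}
We now evaluate
$$
\mathcal I=\frac1{2a^3w}\iint Y(\mu_1-\mu_2)=-\frac1{2a^3}\iint Z\cdot\nabla(\mu_1-\mu_2)
$$
in two ways.

\smallskip
\emph{Step 2: evaluation by the kinetic equation.} Take in \eqref{mom} a vector-valued $\eta$ with $\la v\otimes\eta\ra=I$, and subtract the equations for $i=1$ and $i=2$. The terms $\cT g$ and $\nabla U$ cancel. Test the result against $\eps Z/a^3=Z/\delta$.

By \eqref{kl} and \eqref{Z}, the term $\cT(k_1-k_2)$ contributes $O(\eps/\delta\ell)=O(\xi/\ell)\to0$. The right-hand sides contribute $O(L\sqrt w/\delta+\eps/\delta)=O(Lw/a+\xi)\to0$. This is where the assumption $w=o(a)$ is needed.

There remain the integrals of $(\nabla V_i/\delta)\cdot W_i$ against $Z$. We use \eqref{force}. Since $W_i$ is both $\cR_2$ and $O(1/\eps)$, the part $\cR_2+\eps\cR_1$ contributes $O(\mathbf E)+o(1)$. The product of $bn$ with $k_i$ or $l_i$ is $O(\eps/\sqrt w)_{L^1}$. The product with $g$ is handled by Lemma \ref{L-nc}, with $c$ a multiple of a component of $b\,Z\otimes n$. Hence
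\begin{equation}\label{I1}
\varlimsup|\mathcal I|\lesssim\mathbf E .
\end{equation}

\smallskip
\emph{Step 3: evaluation by the free energy.} Because $\xi=o(\ell)$, Taylor's formula gives
$$
\frac{Y^z-Y}{a\sqrt w}=z\cdot\sqrt w\,\nabla Y+o(1)_{L^2},\qquad\frac{Y^z}{\sqrt w}=\frac Y{\sqrt w}+o(1)_{L^2}.
$$
Insert \eqref{Psi+} and \eqref{Psi-} into \eqref{pair}, and note that $a^3w=a\eps\sqrt w$. By \eqref{Y} and \eqref{ab0}, the terms $\fa\cR_2$ contribute $O(L\mathbf E)+o(1)$. Since $Y$ is bounded, the term $\sqrt w\,\cR_1$ contributes $O(\mathbf E)+o(1)$, and the term $O(\eps)_{L^1}$ contributes $O(a)$. Using $[zN]=-P$, we obtain
$$
\mathcal I=\iint\Big(\sqrt w\,\nabla Y\cdot P+\frac Y{\sqrt w}s'(\vp)b-\frac Y{\sqrt w}\vp N_0\Big)+O(L\mathbf E)+o(1).
$$
The term in $N_0$ is $O(L\mathbf E)+o(1)$, by \eqref{Y} and Lemma \ref{L-nc}. In the first term, write $P=bn+R$ and integrate by parts:
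$$
\int\Big(\nabla Y\cdot n\,s(\vp)+\frac Y{\sqrt w}s'b\Big)dx=-\int\frac Y{\sqrt w}s'R_0\,dx-\int Ys\Div n\,dx .
$$
The last integral is $O(\sqrt w)$. By \eqref{Y}, and since $b\,n\cdot R=bR_0+\cR_1$,
$$
\mathcal I=\iint\zeta\,(H_1'-\vk s')\,bR_0+O(L\mathbf E)+o(1).
$$
Now $H_1'-\vk s'=s\vk'$. Comparing with \eqref{I1}, we find
\begin{equation}\label{I2}
\varlimsup\Big|\iint\zeta\,s\vk'\,bR_0\Big|\lesssim L\mathbf E .
\end{equation}

\smallskip
\emph{Step 4: the tails of the profile.} Let $\varsigma=(1-s\vk')^2$ and $\psi_L(\vp)=\int_0^\vp\varsigma s$. Since $\varsigma$ is bounded and vanishes for $|\vp|\le\tanh L$, one has $|\psi_L|\lesssim e^{-L}$. Also
$$
\int\varsigma b^2dx=-\int\psi_L(\vp)\Div n\,dx-\int\varsigma bR_0\,dx,
$$
so that $\int\varsigma b^2\lesssim e^{-L}+\int R_0^2$. By the Cauchy--Schwarz inequality, $\int|(1-s\vk')bR_0|$ obeys the same bound. Adding this to \eqref{I2} completes the proof. \qed

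\section{Asymptotic behavior of the flux terms}\label{S-flux}

\subsection{The capillary stress}

Set
$$
\mathcal C(t)=-\frac1{2\eps^2}\sum_i\int\rho_i\nabla V_i\cdot U\,dx .
$$

\begin{Prop}\label{P-cap}
One has $\mathcal C=\int(P\otimes P:\nabla U+\cR_1)\,dx$. Moreover, $\mathcal C$ is bounded in $L^\infty(0,T)$.
\end{Prop}

\begin{proof}
By symmetry,
$$
\mathcal C=-\frac1{2\eps^2}\iint\lambda\rho_1\rho_2^z\ \nabla J(z)\cdot\frac{U^z-U}\xi\,dzdx .
$$
Since $\Div U=0$, the kernel $\nabla J\cdot(U^z-U)$ has zero integral in $z$, both at fixed $x$ and at fixed $x+\xi z$. So we may replace $\lambda\rho_1\rho_2^z$ by $\Psi(\rho_1,\rho_2^z)$. By \eqref{J}, this already gives $|\mathcal C|\lesssim\int[e]\,dx$.

Let $\mathfrak k=-(z\cdot\nabla U)\cdot\nabla J/J$. This function is bounded and even in $z$, and $[\mathfrak k]=0$. Replacing $(U^z-U)/\xi$ by $z\cdot\nabla U$ costs at most $C\int[e\min(1,\xi|z|)]\,dx$. The integrand is $\cR_1$, because $e\lesssim(1+|z|^2)b^2+\cR_1$. By Lemma \ref{L-rem}, \eqref{Ndec} and parity,
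$$
\mathcal C=\int\big(\tfrac14[\mathfrak k\,(z\cdot P)^2]-b\,[\mathfrak k\,(z\cdot n)N_1]+\cR_1\big)dx .
$$
Integrating by parts in $z$ shows that the first term is $P\otimes P:\nabla U$.

The second term is a finite sum of expressions $\zeta b\,[p(z)N_1]$, with $\zeta$ Lipschitz and $|p|\lesssim1+|z|$. By \eqref{Ndec}, we may take $p$ orthogonal to affine functions. Then $[pN_1]=-[p\,\Phi_2^z]/(2a\sqrt w)$. The map $\Phi_2\mapsto[p\,\Phi_2^z]$ is a Fourier multiplier of size $O(\min(1,\xi^2|k|^2))$. By \eqref{Four},
$$
\Big|\int\zeta b\,[pN_1]\,dx\Big|\lesssim\xi\|\nabla(\zeta b)\|_{L^2_x}\lesssim\frac\xi w=a\to0 .\qedhere
$$
\end{proof}

\subsection{The kinetic stress}

The next estimate is a variant of the flux decomposition in \cite[Section 6]{GSR}. Write
$$
\la AG\ra=\rho\la Ay^2\ra+2\rho\la\hat A\mathcal Ly\ra,
$$
and use \eqref{sqrt} for $G$. Since $|\lA\hat A(y'y'_*-yy_*)\rA|\lesssim\la(1+|v|)y^2\ra$, Lemma \ref{L-relax}(b) yields
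\begin{equation}\label{flux}
\big|\eps^{-2}\la AG\ra+2\lA\hat Aq\rA\big|\lesssim L\,\eps^{-2}\fh+e^{-L}|q|_* .
\end{equation}

After extraction, $\tilde u\to u$, $q\to\bar q$ and $q_{ik}\to\bar q_{ik}$ weakly in $L^2$. Then $\|u(t)\|_{L^2}^2\lesssim\cE(t)$. By Lemma \ref{L-relax}(c),
\begin{equation}\label{currents}
\frac j\eps-\rho U=\tilde u+o(1)_{L^1},\qquad\frac{j_1-j_2}{2a\eps}=\vp\,(U+\tilde u)+o(1)_{L^1}.
\end{equation}
For the second relation we also used \eqref{mphi}. The first relation and the conservation of mass give $\Div u=0$.

\begin{Prop}\label{P-visc}
Define $\Xi\in L^2$ by $\lA\hat A\bar q\rA=\nu(S(U)+\Xi)$. Then
$$
\lA\bar q^2\rA\ge2\nu|S(U)+\Xi|^2,\qquad S(u)=\Xi+\pi,
$$
where $\pi(t)$ is a measure with $|\pi(t)|(\bT^3)\lesssim\cE(t)$ for a.e.\ $t$.
\end{Prop}

\begin{proof}
The limit $\bar q$ inherits the collision symmetries of $q$. For $S$ symmetric and traceless, let $\mathfrak q=(\hat A+\hat A_*-\hat A'-\hat A'_*):S$. Then $\lA\bar q\,\mathfrak q\rA=4\lA\hat A\bar q\rA:S$ and $\lA\mathfrak q^2\rA=8\nu|S|^2$. The first assertion follows from the Cauchy--Schwarz inequality.

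Next, $q$ is the average of the four $q_{ik}$, each multiplied by
$$
\frac{\sqrt{G_i'G'_{k*}}+\sqrt{G_iG_{k*}}}{\sqrt{G'G'_*}+\sqrt{GG_*}} .
$$
This factor is at most $2$ and tends to $1$ in measure. Hence $\bar q=\frac14\sum\bar q_{ik}$. The function $\Gamma'(G_i)\sqrt{G_i}$ is bounded and tends to $1$ in measure, and $\sqrt{G_k}\to1$ in $L^2$ with the weight $(1+|v|)M$. Therefore $\frac12(C_1+C_2)\to2\lA\eta\bar q\rA$ in the sense of distributions.

Take $\eta$ even in \eqref{mom}. Then the term in $\mu_i$ vanishes, and so does the contribution of $g$ to $W_i$. By \eqref{force}, \eqref{kl} and $\delta\lesssim1$, we have $\nabla V_i\cdot W_i=\|\eta\|_+\cR_1$, with a constant independent of $\eta$. In the limit,
$$
\la\eta\,v\otimes v\ra:S(U+u)-2\lA\eta\bar q\rA
$$
is a measure whose mass on $I\times\bT^3$ is $\lesssim\|\eta\|_+\int_I\cE$, for every interval $I$. Let $\eta$ tend to a component of $\hat A$ in the norm $\|\cdot\|_+$, and use \eqref{nu}.
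\end{proof}

\section{Proof of Theorem \ref{T-main}}\label{S-proof}

\subsection{Transport of the interface}

The family $\psi(\vp)$ is bounded in $L^\infty_tW^{1,1}_x$. By \eqref{currents}, $\partial_tm$ is bounded in $L^1_tW^{-1,1}_x$. With \eqref{mpsi}, the Aubin--Lions argument shows that, after extraction, $m$ and $\vp$ converge in $L^1$ to some $\bar m$ with $|\bar m|=1$. Passing to the limit in the conservation of mass gives
$$
\partial_t\bar m+\Div(\bar m(U+u))=0,\qquad\bar m(0)=\chi(0).
$$

Let
$$
\mathcal B(t)=\int(\chi-\bar m)\tilde d\,dx=\int|\chi-\bar m||\tilde d|\,dx,\qquad\mathcal N(t)=\int|\chi-\bar m||u|\,dx .
$$
The function $\chi$ is transported by $U$, and $\int\chi u\cdot\nabla\tilde d=\int u\cdot\nabla|\tilde d|=0$. Also $|(\partial_t+U\cdot\nabla)\tilde d|\lesssim|\tilde d|$. Therefore
\begin{equation}\label{B}
\mathcal B(t)\lesssim\int_0^t(\mathcal B+\mathcal N).
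\end{equation}
By Proposition \ref{P-visc} and Lemma \ref{L-trace} below,
\begin{equation}\label{Nb}
\mathcal N\lesssim\sqrt{\mathcal B}\,\big(\sqrt\cE+\|\Xi\|_{L^2_x}\big)+\cE .
\end{equation}

\subsection{The modulated free energy inequality}

Test the conservation laws in Definition \ref{D-sol} against $U$, $\frac12|U|^2$ and $\Div n$. With \eqref{Eexp} and \eqref{diss}, we obtain for a.e.\ $t$
\begin{equation}\label{mod}
\cE_\eps(t)\le\mathcal K_\eps(t):=\cE_\eps(0)-\int_0^t\!\!\int|q|_*^2+\int_0^t(I_1+I_2+I_3-\mathcal C),
\end{equation}
where
\begin{align*}
I_1&=-\int\Big(\frac j\eps-\rho U\Big)\cdot(\partial_tU+U\cdot\nabla U)\,dx,\\
I_2&=-\frac1{\eps^2}\int\nabla U:\big(\la AG\ra dx+d\Theta\big),\\
I_3&=\frac\sigma2\int\Big(m\,\partial_t\Div n+\frac{j_1-j_2}{2a\eps}\cdot\nabla\Div n\Big)dx .
\end{align*}
Below, all limits are taken after integration on $(0,t)$, and $\mathbf E=\int_0^t\cE$.

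\smallskip
\emph{The fluid terms.} By \eqref{currents} and \eqref{NS2}, the term $I_1$ tends to
$$
2\nu\int S(u):S(U)-\frac\sigma2\int\chi\,u\cdot\nabla\Div n .
$$
By \eqref{flux}, the term $I_2$ is $2\nu\int(S(U)+\Xi):S(U)$, up to an error $O(L\mathbf E+e^{-L})+o(1)$. The dissipation is bounded from below by Proposition \ref{P-visc}. The three viscous terms add up to at most
$$
2\nu\int\Big(-|S(U)+\Xi|^2+(S(U)+\Xi):S(U)+(\Xi+\pi):S(U)\Big),
$$
and this is $\le-2\nu\int|\Xi|^2+C\cE$.

\smallskip
\emph{The interface terms.} The field $U\Div n-U\cdot\nabla n+n\cdot\nabla U$ is divergence-free. By \eqref{mpsi} and \eqref{currents}, therefore,
$$
I_3=-\int bP\cdot(\partial_tn+U\cdot\nabla n-n\cdot\nabla U)+\frac\sigma2\int\bar m\,u\cdot\nabla\Div n+o(1).
$$
In Proposition \ref{P-cap}, we substitute
$$
P\otimes P=R\otimes R+b(n\otimes P+P\otimes n)-b^2n\otimes n .
$$
Set $\zeta=n\otimes n:\nabla U$ and $\mathbf g=\partial_tn+U\cdot\nabla n+\sum_kn_k\nabla U_k-\zeta n$. Then
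$$
I_3-\mathcal C=\int\Big(-bP\cdot\mathbf g-\zeta\,bR_0+\frac\sigma2\bar m\,u\cdot\nabla\Div n+\cR_1\Big)dx+o(1).
$$

Since $(\partial_t+U\cdot\nabla)d$ vanishes on $\Sigma(t)$, its gradient is normal there. This means that $\mathbf g=0$ on $\Sigma(t)$, so that $|\mathbf g|\lesssim\min(1,|d|)$. Also
$$
\mathbf g\cdot n=\tfrac12(\partial_t+U\cdot\nabla)|n|^2+\zeta(1-|n|^2)=O(\min(1,d^2)).
$$
Hence $bP\cdot\mathbf g=b^2n\cdot\mathbf g+bR\cdot\mathbf g=\cR_1$, by Lemma \ref{L-rem}. The term $\zeta bR_0$ is controlled by Proposition \ref{P-equi}. The terms in $u\cdot\nabla\Div n$ coming from $I_1$ and $I_3$ add up to $O(\mathcal N)$.

We have proved that, for every $t\le T$ and $L\ge1$,
\begin{equation}\label{Klim}
\varlimsup\mathcal K_\eps(t)\le\int_0^t\big(CL\,\cE+C\mathcal N-2\nu\|\Xi\|_{L^2_x}^2\big)+Ce^{-L}.
\end{equation}

\subsection{End of the proof}

The functions $\mathcal K_\eps$ are uniformly bounded. By Fatou's lemma, $\cE(t)$ is at most the right-hand side of \eqref{Klim} for a.e.\ $t$. Add \eqref{B}, and absorb $\Xi$ by means of \eqref{Nb}. This gives
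$$
(\cE+\mathcal B)(t)\le CL\int_0^t(\cE+\mathcal B)+Ce^{-L}\qquad\text{for all }L\ge1 .
$$
By Gronwall's inequality, $\cE+\mathcal B\le Ce^{(Ct-1)L}$. Letting $L\to\infty$ shows that $\cE=\mathcal B=0$ a.e.\ on $(0,1/C)$. Iterating, the same holds on $(0,T)$. In particular $\bar m=\chi$, $u=0$, and $\varlimsup\mathcal K_\eps(t)\le0$ for every $t$.

It remains to obtain uniformity in time. The integrand $I_1+I_2+I_3-\mathcal C$ is $O(1)$ in $L^2_t$ plus $o(1)$ in $L^1_t$, by \eqref{flux}, \eqref{currents} and Proposition \ref{P-cap}. So
$$
\mathcal K_\eps(t')\le\mathcal K_\eps(t)+C\sqrt{t'-t}+o(1),\qquad\text{uniformly for }t\le t'.
$$
Hence $\cE_\eps\to0$ in $L^\infty(0,T)$. This gives the convergence of the relative entropies. It also gives that of $j/\eps$, because $|j-\eps\rho U|^2\le2\rho\fh$ and $\rho\to1$ in $L^\infty_tL^1_x$.

Likewise, by \eqref{currents}, $m(t)\to\chi(t)$ in the sense of distributions, uniformly in $t$. Together with \eqref{mpsi} and the bound on $\psi(\vp)$ in $L^\infty_tW^{1,1}_x$, this gives convergence in $L^\infty_tL^1_x$. \qed

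\appendix

\section{The free energy density and the initial data}

\begin{proof}[Proof of Lemma \ref{L-Psi}]
Since $\Psi$ is even in $\gamma$, it is a smooth function of $(\alpha,\beta,a^2)$ near $0$. It vanishes at $\alpha=\beta=0$, together with its gradient in $(\alpha,\beta)$. For $a=0$, expanding $h$ gives the quadratic part $2\alpha^2-\alpha\beta+\frac16\beta^2$. This proves (a).

Let $\Psi_0$ be the function $\Psi$ for $a=0$. Minimizing in $r_2$ gives
$$
\Psi_0\ge r_1\ln r_1-2r_1+3-e^{1-r_1}.
$$
The right-hand side vanishes with its derivative at $r_1=1$. Its second derivative $1/r_1-e^{1-r_1}$ is positive for $r_1\ne1$. So $\Psi_0>0$ except at $(1,1)$, and $\Psi_0$ is superlinear at infinity. Since $\Psi\ge\Psi_0-Ca^2(1+r_1+r_2)$, we obtain (b). In particular $\Psi\ge0$.

For (c), there is nothing to prove if the projection is one of the points $(1\pm a,1\mp a)$. Otherwise, project $r_1$ first and $r_2$ next. The derivatives $\partial_1\Psi$ and $\partial_2\Psi$ are increasing in both variables, and vanish at these two points. Hence they have the required sign along both segments.
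\end{proof}

To construct initial data, let $\vp_0=\tanh\big(\tilde d(0,\cdot)/(\sqrt{24}\,w)\big)$ and take
$$
f_i(0)=\rho_iM(v-\eps U(0)),\qquad\rho_{1,2}=1\pm a\vp_0-\tfrac14a^2(1-\vp_0^2).
$$
Then $m(0)=\vp_0\to\chi(0)$ and $j(0)/\eps\to U(0)$. The set $\cX$ is empty, and
$$
N=\frac{\vp_0-\vp_0^z}{2a\sqrt w}+O(a)_{L^2},\qquad b_1=\frac{s(\vp_0)}{\sqrt w}+O(a)_{L^2}.
$$
By the upper bound in Lemma \ref{L-phi} and the coarea formula,
$$
\int[e]\,dx\le\int\Big(\frac w2|\nabla\vp_0|^2+\frac{s(\vp_0)^2}{2w}\Big)dx+o(1)\to\sigma|\Sigma(0)| .
$$
This proves \eqref{prep}.

\section{A trace inequality}

The following is a version, for the symmetric gradient, of a slicing argument in \cite{FH}.

\begin{Lem}\label{L-trace}
Let $|\bar m|\le1$ and $\mathcal B=\int|\chi-\bar m||\tilde d|\,dx$. Let $u\in L^2(\bT^3)$ satisfy $S(u)=\Xi+\pi$, where $\Xi\in L^2$ and $\pi$ is a finite measure. Then, uniformly in $t\in[0,T]$,
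$$
\int|\chi-\bar m||u|\,dx\lesssim\sqrt{\mathcal B}\,\big(\|u\|_{L^2}+\|\Xi\|_{L^2}\big)+|\pi|(\bT^3).
$$
\end{Lem}

\begin{proof}
By mollification, we may assume that $u$, $\Xi$ and $\pi$ are smooth. Away from $\Sigma(t)$, the bound follows from the Cauchy--Schwarz inequality.

Cover a neighborhood of $\Sigma(t)$ by a bounded number of small balls. Each ball lies in three cylinders of fixed size, whose unit axes $\mathbf e$ form a basis and satisfy $\mathbf e\cdot\nabla d\ge\frac12$ on the cylinder. On each segment parallel to the axis, the derivative of $u\cdot\mathbf e$ is $\mathbf e\cdot S(u)\mathbf e$, and $d$ is increasing. Hence, with integrals taken along the segment,
$$
\sup|u\cdot\mathbf e|\lesssim\int(|u|+|\Xi|+|\pi|),\qquad\Big(\int|\chi-\bar m|\Big)^2\lesssim\min\Big(1,\int|\chi-\bar m||\tilde d|\Big).
$$
Multiply these bounds, integrate over the cross-section, and apply the Cauchy--Schwarz inequality.
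\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} H. Abels, J. Fischer, M. Moser, \emph{Approximation of classical two-phase flows of viscous incompressible fluids by a Navier--Stokes/Allen--Cahn system}, arXiv:2311.02997.

\bibitem{AL} H. Abels, D. Lengeler, \emph{On sharp interface limits for diffuse interface models for two-phase flows}, Interfaces Free Bound. 16 (2014), 395--418.

\bibitem{ASR} D. Ars\'enio, L. Saint-Raymond, \emph{From the Vlasov--Maxwell--Boltzmann system to incompressible viscous electro-magneto-hydrodynamics}, Vol. 1, EMS, 2019.

\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, \emph{Fluid dynamic limits of kinetic equations II}, Comm. Pure Appl. Math. 46 (1993), 667--753.

\bibitem{BELM1} S. Bastea, R. Esposito, J. L. Lebowitz, R. Marra, \emph{Binary fluids with long range segregating interaction I}, J. Stat. Phys. 101 (2000), 1087--1136.

\bibitem{BELM2} S. Bastea, R. Esposito, J. L. Lebowitz, R. Marra, \emph{Hydrodynamics of binary fluid phase segregation}, Phys. Rev. Lett. 89 (2002), 235701.

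\bibitem{BELM3} S. Bastea, R. Esposito, J. L. Lebowitz, R. Marra, \emph{Sharp interface motion of a binary fluid mixture}, J. Stat. Phys. 124 (2006), 445--483.

\bibitem{BL} S. Bastea, J. L. Lebowitz, \emph{Spinodal decomposition in binary gases}, Phys. Rev. Lett. 78 (1997), 3499--3502.

\bibitem{CCELM} E. Carlen, M. C. Carvalho, R. Esposito, J. L. Lebowitz, R. Marra, \emph{Free energy minimizers for a two-species model with segregation and liquid-vapour transition}, Nonlinearity 16 (2003), 1075--1105.

\bibitem{DPL} R. J. DiPerna, P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{EGM} R. Esposito, Y. Guo, R. Marra, \emph{Phase transition in a Vlasov--Boltzmann binary mixture}, Comm. Math. Phys. 296 (2010), 1--33.

\bibitem{FH} J. Fischer, S. Hensel, \emph{Weak-strong uniqueness for the Navier--Stokes equation for two fluids with surface tension}, Arch. Ration. Mech. Anal. 236 (2020), 967--1087.

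\bibitem{FLS} J. Fischer, T. Laux, T. Simon, \emph{Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal. 52 (2020), 6222--6233.

\bibitem{GSR} F. Golse, L. Saint-Raymond, \emph{The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials}, J. Math. Pures Appl. 91 (2009), 508--552.

\bibitem{Gr} H. Grad, \emph{Asymptotic theory of the Boltzmann equation II}, in Rarefied Gas Dynamics (Paris, 1962), Vol. I, Academic Press, 1963, 26--59.

\bibitem{HL} S. Hensel, Y. Liu, \emph{The sharp interface limit of a Navier--Stokes/Allen--Cahn system with constant mobility}, arXiv:2201.09423.

\bibitem{KPW} M. K\"ohne, J. Pr\"uss, M. Wilke, \emph{Qualitative behaviour of solutions for the two-phase Navier--Stokes equations with surface tension}, Math. Ann. 356 (2013), 737--792.

\bibitem{Li} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications III}, J. Math. Kyoto Univ. 34 (1994), 539--584.

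\bibitem{LM} P.-L. Lions, N. Masmoudi, \emph{From the Boltzmann equations to the equations of incompressible fluid mechanics II}, Arch. Ration. Mech. Anal. 158 (2001), 195--211.

\bibitem{SR} L. Saint-Raymond, \emph{Convergence of solutions to the Boltzmann equation in the incompressible Euler limit}, Arch. Ration. Mech. Anal. 166 (2003), 47--80.

\end{thebibliography}

\end{document}
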